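\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\E}{\mathbb{E}}

\title{Approximating Treedepth and Weighted Tree Search\\ with Weighted Medians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The treedepth of a graph is the worst-case number of queries needed to find a
hidden vertex, when each query deletes a vertex and reveals the component that
holds the target. Recursing on balanced separators approximates it within a
factor $O(\log^{3/2} n)$, of which a factor $\log n$ pays for the depth of the
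recursion. We remove that factor.

We obtain a polynomial-time $O(\sqrt{\log \tw})$-approximation for treedepth,
where $\tw$ is the treewidth, and a constant-factor approximation on graphs
excluding a fixed minor. On all graphs, and with arbitrary query costs, we
obtain a constant factor in time $2^{O(\tw)} n^{O(1)}$. This answers the
question whether treedepth has a single-exponential constant-factor
approximation. It also gives a polynomial-time constant-factor approximation
for binary search on trees with non-uniform costs, where the best previous
ratio was $O(\sqrt{\log n})$.

The main tool is a derandomization theorem: every randomized search strategy
can be turned into a deterministic one that pays, on \emph{every} target, at
most a constant times the expected cost. The deterministic strategy queries
weighted medians, with the weights placed on the queries that the randomized
strategy is about to make.
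\end{abstract}

\section{Introduction}\label{sec:intro}

Binary search locates a hidden vertex of a path by deleting a vertex and asking
on which side the target lies. The same game can be played on any connected
graph $G=(V,E)$ with $n$ vertices. The searcher keeps a connected set of
\emph{candidates}, initially $V$. A query to a candidate $u$ either reveals that
$u$ is the target, which ends the search, or deletes $u$ and names the component
of the remaining candidates that contains the target. The smallest worst-case
number of queries is the \emph{treedepth} $\td(G)$, also known as the vertex
ranking number and as the minimum elimination tree height. It measures the
parallel time of sparse matrix factorization, and it is a basic parameter in the
theory of sparse graphs~\cite{BGHK,NO}. If querying $u$ costs $c(u)>0$, we write
$\td(G,c)$ for the smallest worst-case total cost.

The standard way to approximate treedepth is to query a balanced separator and
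recurse~\cite{BGHK}. There are $O(\log n)$ levels, and each level is charged the
full optimum. With the separators of Feige, Hajiaghayi and Lee~\cite{FHL}, the
ratio is $O(\log n\sqrt{\log\tw})$, where $\tw$ is the treewidth of $G$. A
different method gives the ratio $O(\tw\log^{3/2}\tw)$~\cite{CNP}. These are the
best polynomial-time guarantees known to us. Even with exact separators, the
analysis of the recursion loses $\log n$, and it has been asked whether a
constant factor can be achieved in time $2^{O(\td)}n^{O(1)}$~\cite{CNP,NPS}.

The difficulty is that a small part of the graph may be much harder to search
than a large one, so the number of vertices is the wrong quantity to balance. We
find the right quantity using an idea of Emamjomeh-Zadeh, Kempe and
Singhal~\cite{EKS}. For a related search problem with noisy answers, they
maintain weights on the vertices, query a weighted median so that any direction
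given in response keeps at most half of the weight, and update the weights
multiplicatively. We apply this idea twice. With weights on the possible
targets, it yields a good \emph{randomized} strategy (Section~\ref{sec:average}).
With weights on the upcoming queries of that strategy, it removes the randomness
(Section~\ref{sec:worst}):

\begin{theorem}\label{thm:derand}
Let $G$ be a connected graph with positive query costs. Given a list of search
strategies and a probability distribution on the list, one can compute in
polynomial time a single strategy whose cost on each target $v$ is at most $176$
times the expected cost of the listed strategies on $v$.
\end{theorem}

Some loss is unavoidable: on a clique, a random order finds every target with
$(n+1)/2$ queries in expectation, while the treedepth is $n$.

Together, the two steps show that treedepth can be approximated as well as
balanced separators can, up to a constant factor. In Section~\ref{sec:approx},
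we derive the following consequences.

\begin{theorem}\label{thm:poly}
There is a randomized polynomial-time algorithm that, with high probability,
approximates $\td(G)$ within a factor $O(\sqrt{\log(\tw+2)})$. On graphs
excluding a fixed minor, the factor is $O(1)$. For arbitrary graphs and costs,
$\td(G,c)$ can be approximated within $O(\sqrt{\log n})$.
\end{theorem}

\begin{theorem}\label{thm:fpt}
There is a deterministic algorithm that approximates $\td(G,c)$ within an
absolute constant factor, and whose running time is $2^{O(\tw)}$ times a
polynomial in the input length.
\end{theorem}

Since $\tw<\td$, Theorem~\ref{thm:fpt} answers the question above. All of our
algorithms output a strategy that attains the stated bound.

\subsection*{Search on Trees with Costs}

With unit costs, an optimal strategy for a tree can be found in linear
time~\cite{Schaffer,OP}. With non-uniform costs on the vertices or edges, the
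problem is NP-hard~\cite{Der,CJLV}. The approximation ratio was improved from
$O(\log n)$~\cite{Der} to $O(\log n/\log\log\log n)$~\cite{CJLV}, then to
$O(\log n/\log\log n)$~\cite{CKLPV}, and then to $O(\sqrt{\log n})$ by
Dereniowski, Kosowski, Uzna\'nski and Zou~\cite{DKUZ}, who also gave a
quasipolynomial-time approximation scheme. Constant factors were known in
special cases, such as monotone costs~\cite{DW}, while the general case remained
open. We settle it.

\begin{theorem}\label{thm:trees}
Minimizing the worst-case cost of searching a tree has a deterministic
polynomial-time constant-factor approximation, both for vertex queries and for
edge queries with arbitrary positive costs.
\end{theorem}

For vertex queries as defined above, this is a special case of
Theorem~\ref{thm:fpt}. Appendix~\ref{app:trees} treats edge queries, as well as
the convention that a last remaining candidate need not be queried.

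\subsection*{Related Work}

In the model of~\cite{EKS}, a query returns the first edge of a shortest path to
the target. On trees, this is the same information as in our game. On other
graphs the two models differ, and we use the method of~\cite{EKS} rather than
its theorems.

Computing treedepth is NP-hard~\cite{Pothen}, and so is approximating it within
some constant larger than $1$~\cite{BNS}. It can be computed exactly in time
$2^{O(\td^2)}n^{O(1)}$~\cite{RRSS,NPS}. The ratio of Czerwi\'nski, Nadara and
Pilipczuk~\cite{CNP} quoted above improves on one that follows from the
excluded-minor theorem of Kawarabayashi and Rossman~\cite{KR}. For cutwidth and
pathwidth, where recursive partitioning also loses $\log^{3/2}n$, Bansal,
Katzelnick and Schwartz~\cite{BKS} reached $\log^{1+o(1)}n$ by a metric
decomposition method.

It is known that the factor $\log n$ can be avoided for \emph{average-case}
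objectives. Charikar and Chatziafratis~\cite{CC} showed this for hierarchical
clustering. Szyfelbein~\cite{Szy} obtained a constant factor for average-case
search with costs on trees, and $O(\sqrt{\log n})$ on general graphs. Our
Lemma~\ref{lem:average} is a version of their argument, and
Lemma~\ref{lem:mw} is the usual way of solving a game with multiplicative
weights~\cite{FS}. We include both proofs for completeness.

The new ingredient is Theorem~\ref{thm:derand}. Its closest predecessors concern
trees with unit costs, where linear programming relaxations can be rounded with
a loss of a factor $2$; see Angelidakis, Makarychev and Oreshchenko~\cite{AMO}
and Sadeh, Kaplan and Zwick~\cite{SKZ}. Our proof also uses two familiar
devices: threshold rounding of a fractional cut, and the doubling of a time
horizon, as in algorithms for minimum latency~\cite{Blum}.

\subsection*{Notation and Preliminaries}

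We assume that $G$ is connected and $n\ge2$; components can be handled
separately. Costs and probabilities are rational, and logarithms are base $2$.
For a function $f$ on vertices, $f(S)=\sum_{u\in S}f(u)$. We identify a vertex
set $K$ with the subgraph it induces, and write $K-X$ for the subgraph induced
by $K\setminus X$.

A linear order $\pi$ of $V$ defines a strategy: always query the $\pi$-first
candidate. Every deterministic strategy arises in this way, by listing the
vertices of its decision tree from the top down. We therefore identify
strategies with orders. An order can also be run from any connected initial set
$K\subseteq V$. Let $A_\pi(K,v)$ be the set of vertices it then queries if the
target is $v\in K$, and let $\cost_\pi(v)=c(A_\pi(V,v))$. Thus
$\td(G,c)=\min_\pi\max_v\cost_\pi(v)$. Since $v\in A_\pi(V,v)$, we have
$\td(G,c)\ge\max_v c(v)$.

We will use the following description:
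\begin{equation}\label{eq:path}
u\in A_\pi(K,v)\iff\text{$u$ is the $\pi$-first vertex of some $u$--$v$ path in $K$.}
\end{equation}
Indeed, when $u$ is queried, it is the first vertex of a connected set
containing $v$. Conversely, a $u$--$v$ path stays among the candidates until one
of its vertices is queried, and that vertex must be its first one. It follows
from \eqref{eq:path} that for connected sets $K'\subseteq K$ and $v\in K'$,
\begin{equation}\label{eq:restrict}
A_\pi(K',v)\subseteq A_\pi(K,v)\cap K'.
\end{equation}

To \emph{query a set} $X$ means to query its vertices in some fixed order,
skipping those that are no longer candidates. This costs at most $c(X)$. If the
candidate set was $Z$, then either the target is found, or the new candidate set
is a component of $Z-X$.

Given weights $w$ on $K$, a set $X\subseteq K$ is \emph{$\beta$-balanced} if
every component of $K-X$ has weight at most $\beta w(K)$. In a tree, a weighted
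median forms a $\frac12$-balanced set, and in general graphs, balanced sets take
over its role. Let $\alpha\ge1$ and $\beta<1$. An
\emph{$(\alpha,\beta)$-separator routine} for $(G,c)$ receives a connected set
$K$ with positive integer weights of total at most $2n$. It returns a
$\beta$-balanced set whose cost is at most $\alpha$ times that of the cheapest
$\frac12$-balanced set.

\section{Average-Case Model}\label{sec:average}

We begin with the case in which the target is drawn from a known distribution.
Here it suffices to keep querying a set that is balanced for that distribution.

\begin{lemma}\label{lem:average}
Let $w$ be positive integer weights with $w(V)\le2n$, and let
$\gamma=2\alpha/(1-\beta)$. With at most $n$ calls to an
$(\alpha,\beta)$-separator routine, one can compute a strategy $\pi$ such that
for every strategy $\pi^*$,
\[
\sum_v w(v)\cost_\pi(v)\le\gamma\sum_v w(v)\cost_{\pi^*}(v).
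\]
\end{lemma}

\begin{proof}
When the candidate set is $K$, query the set $X_K$ returned by the routine, and
recurse. The sets $X_K$ are non-empty and disjoint, so there are at most $n$
calls. The left-hand side is at most $\sum_K w(K)c(X_K)$, where $K$ ranges over
the sets in the recursion.

Let $W(u)$ be the total weight of the targets for which $\pi^*$ queries $u$.
Then $\sum_v w(v)\cost_{\pi^*}(v)=\sum_u c(u)W(u)$. We claim that
$Y_K=\{u\in K: W(u)>w(K)/2\}$ is $\frac12$-balanced in $K$. Let $M$ be a
component of $K-Y_K$, and let $u$ be its $\pi^*$-first vertex. By
\eqref{eq:path}, $\pi^*$ queries $u$ for every target in $M$, so
$w(M)\le W(u)\le w(K)/2$, as claimed. Hence $c(X_K)\le\alpha c(Y_K)$, and
\[
\sum_K w(K)c(X_K)\le\alpha\sum_u c(u)\sum_{K\ni u:\ w(K)<2W(u)}w(K).
\]
The sets $K$ containing $u$ are nested, and each has at most $\beta$ times the
weight of its predecessor. The inner sum is therefore at most
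$2W(u)/(1-\beta)$.
\end{proof}

Next, we repeatedly increase the weights of the targets that have been served
badly. This produces a list of strategies that is good on average for every
target.

\begin{lemma}\label{lem:mw}
With polynomially many calls to an $(\alpha,\beta)$-separator routine, one can
compute strategies $\pi_1,\dots,\pi_m$, where $m=\lceil n\log n\rceil$, such
that for every $v$,
\[
\frac1m\sum_{i=1}^m\cost_{\pi_i}(v)\le\frac{8\alpha}{1-\beta}\,\td(G,c).
\]
\end{lemma}

\begin{proof}
Write $D=\td(G,c)$ and $\Gamma=c(V)\le nD$. Start with $w_1\equiv1$. In
iteration $i$, obtain $\pi_i$ from Lemma~\ref{lem:average} with the weights
$\hat w_i(v)=\lceil n\,w_i(v)/w_i(V)\rceil$, whose total is at most $2n$. Then
set
\[
w_{i+1}(v)=w_i(v)\bigl(1+\cost_{\pi_i}(v)/\Gamma\bigr).
\]
Taking $\pi^*$ to be optimal for the worst case, we get
\[
\sum_v\frac{w_i(v)}{w_i(V)}\cost_{\pi_i}(v)
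\le\frac1n\sum_v\hat w_i(v)\cost_{\pi_i}(v)\le2\gamma D.
\]
Hence $w_{m+1}(V)\le n(1+2\gamma D/\Gamma)^m\le n\,2^{3\gamma Dm/\Gamma}$. On
the other hand, $1+x\ge2^x$ for $x\in[0,1]$, so
$\log w_{m+1}(v)\ge\sum_i\cost_{\pi_i}(v)/\Gamma$. Comparing the two bounds,
\[
\frac1m\sum_i\cost_{\pi_i}(v)\le\frac{\Gamma\log n}{m}+3\gamma D
\le(1+3\gamma)D\le4\gamma D.\qedhere
\]
\end{proof}

\section{Worst-Case Model}\label{sec:worst}

We now prove Theorem~\ref{thm:derand}. Let $\pi_1,\dots,\pi_m$ be the given
strategies. Throughout this section, $\E$ and $\Pr$ refer to a random index $i$
drawn from the given distribution, and $A_i$ abbreviates $A_{\pi_i}$. For a
connected set $K$ and $v\in K$, define the potential
\[
\Phi_K(v)=\E\bigl[c(A_i(K,v))\bigr],
\]
and put $\Phi_\emptyset(v)=0$. We represent the end of the search by the
candidate set $\emptyset$. By \eqref{eq:restrict}, if the candidate set shrinks
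from $K$ to $K'$, then
\begin{equation}\label{eq:drop}
\Phi_K(v)-\Phi_{K'}(v)\ge\E\bigl[c(A_i(K,v)\setminus K')\bigr].
\end{equation}
Our goal is to pay only a constant times this drop, whatever the target is.

For a tree with unit costs, there is a simple solution. Give each vertex of $K$
the probability that it is the first query of $\pi_i$, and query a weighted
median. For any answer, the first query of $\pi_i$ lies outside $K'$ with
probability at least $\frac12$. We thus pay $1$, and the potential drops by at
least $\frac12$. In general, this fails. The first queries may be cheap and
scattered, while every balanced set is expensive.

We therefore look further ahead. Think of a query to $u$ as lasting $c(u)$ units
of time. Suppose that we know, for most $i$, what $\pi_i$ does during its first
$\tau$ units of time. Give each vertex the expected time spent on it as its
weight. If we can confine the target to a set of weight at most $\tau/2$, then
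the potential drops by $\Omega(\tau)$.

To do so, we simulate each $\pi_i$ for time $2\tau$, always answering its queries
with the component of weight more than $\tau/2$. A cut of cost $O(\tau)$
separates the vertices that survive most of these simulations from the others.
If the target is among the others, then the queries of six simulations suffice
to confine it. If it is among the survivors, then the simulations predict what
most strategies do during their first $2\tau$ units of time, and we repeat with
$\tau$ doubled. The accuracy of the prediction is restored in every round, so
errors do not accumulate, and the costs form a geometric series.

We now make this precise. The search is divided into \emph{phases}. Fix a phase,
and let $K$ be the candidate set at its start. All simulations in the phase
start from $K$, even after the actual candidate set $Z$ has become smaller. A
\emph{$\tau$-preview} consists of sets $R_i\subseteq K$ and functions
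$\mu_i:K\to\mathbb{R}_{\ge0}$ with $\mu_i(K)\le\tau$, such that for every $i$
and every $v\in R_i$,
\begin{equation}\label{eq:preview}
\mu_i(K)=\tau\qquad\text{and}\qquad
\mu_i(S)\le c\bigl(S\cap A_i(K,v)\bigr)\ \text{ for all }S\subseteq K.
\end{equation}
Informally, $\mu_i$ records how $\pi_i$ spends its first $\tau$ units of time
when the target lies in $R_i$.

Algorithm~\ref{alg:look} carries out one simulation, and
Algorithm~\ref{alg:phase} carries out one phase. We write $\partial S$ for the
set of vertices of $K\setminus S$ that have a neighbor in $S$. If the target is
queried at any point, the phase stops and returns $\emptyset$.

\begin{algorithm}[ht]
\caption{\textsc{Look-Ahead}$(K,\pi,\mu,\tau)$}\label{alg:look}
\begin{algorithmic}[1]
\STATE $L\leftarrow K$, $X\leftarrow\emptyset$.
\LOOP
  \STATE Let $u$ be the $\pi$-first vertex of $L$.
  \IF{$c(X)+c(u)>2\tau$}
    \STATE Let $\nu$ equal $c$ on $X$, equal $2\tau-c(X)$ at $u$, and be $0$ elsewhere.
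    \RETURN $(X,L,\nu)$.\label{line:timeout}
  \ENDIF
  \STATE $X\leftarrow X\cup\{u\}$.
  \IF{some component $M$ of $L-\{u\}$ has $\mu(M)>\tau/2$}
    \STATE $L\leftarrow M$.
  \ELSE
    \RETURN $(X,\emptyset,0)$.
  \ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Phase}$(K)$}\label{alg:phase}
\begin{algorithmic}[1]
\STATE $Z\leftarrow K$, $\tau\leftarrow\min_{u\in K}c(u)$.
\STATE For all $i$, let $R_i\leftarrow K$, and let $\mu_i$ put mass $\tau$ on the $\pi_i$-first vertex of $K$.
\LOOP
  \STATE $\mu\leftarrow\E[\mu_i]$.
  \STATE For all $i$, let $(X_i,R'_i,\mu'_i)\leftarrow\textsc{Look-Ahead}(K,\pi_i,\mu,\tau)$.
  \STATE For all $u\in K$, let $p(u)\leftarrow\Pr[u\in R'_i]$.
  \STATE Among the sets $S_\rho=\{u\in K:p(u)\ge\rho\}$ with $\rho\in[\frac34,\frac78]$, let $S$ minimize $c(\partial S)$.\label{line:threshold}
  \STATE Query $\partial S$, and update the candidate set $Z$.\label{line:cut}
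  \IF{$Z\subseteq S$}
    \STATE $\tau\leftarrow2\tau$, and $(R_i,\mu_i)\leftarrow(R'_i,\mu'_i)$ for all $i$.\label{line:double}
  \ELSE
    \STATE $Y\leftarrow Z$.\label{line:else}
    \FOR{six iterations}
      \STATE Choose $j$ minimizing $\mu(Y\cap R'_j)$, and let $Y\leftarrow Y\cap R'_j$.
      \STATE Query $X_j$, and update $Z$.\label{line:median}
    \ENDFOR
    \RETURN $Z$.
  \ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

We call an iteration of the outer loop of Algorithm~\ref{alg:phase} a
\emph{round}. The first lemma lists the properties of the simulations.

\begin{lemma}\label{lem:look}
Suppose that $\mu(K)\le\tau$. Then the pairs $(R'_i,\mu'_i)$ form a
$2\tau$-preview, and for every $i$:
\begin{enumerate}
\item $c(X_i)\le2\tau$.
\item $R'_i$ is empty or a component of $K-X_i$.
\item Every component $M\ne R'_i$ of $K-X_i$ has $\mu(M)\le\tau/2$.
\end{enumerate}
\end{lemma}

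\begin{proof}
A vertex is added to $X$ only if the total cost remains at most $2\tau$. At the
start of each iteration of Algorithm~\ref{alg:look}, $L$ is a component of
$K-X$. The other components of $K-X$ were split off from $L$ earlier. Since
$\mu(K)\le\tau$, at most one component of $L-\{u\}$ has weight more than
$\tau/2$, and that one is never split off. This proves the three numbered
claims.

If $R'_i=\emptyset$, then $\mu'_i=0$, and \eqref{eq:preview} is vacuous.
Otherwise, the simulation returned in line~\ref{line:timeout}, and
$\mu'_i(K)=2\tau$. For any target $v\in R'_i$, all simulated answers were
correct, so $X_i\cup\{u\}\subseteq A_i(K,v)$. As $\mu'_i$ is supported on this
set and $\mu'_i\le c$, condition \eqref{eq:preview} holds with $2\tau$ in place
of $\tau$.
\end{proof}

\begin{lemma}\label{lem:invariant}
At the start of each round, the pairs $(R_i,\mu_i)$ form a $\tau$-preview, and
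$\Pr[v\in R_i]\ge\frac34$ for all $v\in Z$. In particular, $\mu(K)\le\tau$.
\end{lemma}

\begin{proof}
Initially $R_i=K$. The first vertex of $K$ is queried for every target and
costs at least $\tau$, so \eqref{eq:preview} holds. In line~\ref{line:double},
the new pairs form a preview by Lemma~\ref{lem:look}, and every
$v\in Z\subseteq S$ has $p(v)\ge\frac34$.
\end{proof}

Next, we bound the cost of the cut.

\begin{lemma}\label{lem:cut}
The set $S$ chosen in line~\ref{line:threshold} satisfies
$c(\partial S)\le16\tau$.
\end{lemma}

\begin{proof}
Let $x(u)=\Pr[u\in X_i]$, so that $\sum_u c(u)x(u)=\E[c(X_i)]\le2\tau$. Consider
adjacent vertices $u,u'\in K$. If $u'\in R'_i$, then $u\in R'_i\cup X_i$, because
$R'_i$ is a component of $K-X_i$. Hence $p(u')\le p(u)+x(u)$. It follows that
$u\in\partial S_\rho$ is possible only if $p(u)<\rho\le p(u)+x(u)$. For $\rho$
uniform in $[\frac34,\frac78]$, this has probability at most $8x(u)$. The average
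of $c(\partial S_\rho)$ is therefore at most $16\tau$.
\end{proof}

The following lemma is our counterpart of the halving property of a weighted
median.

\begin{lemma}\label{lem:half}
Every phase terminates. If it returns $K'$, then $\mu(K')\le\tau/2$, where $\mu$
and $\tau$ are those of its last round.
\end{lemma}

\begin{proof}
Once $2\tau\ge c(K)$, no simulation returns in line~\ref{line:timeout}. All
$R'_i$ are then empty, so $S=\emptyset$, and the round is the last one.

The bound is trivial for $K'=\emptyset$, so assume that the target is not found.
After line~\ref{line:cut}, $Z$ is connected and avoids $\partial S$, so it is
either contained in $S$ or disjoint from it. In line~\ref{line:else}, we thus
have $p(u)<\frac78$ for all $u\in Y$. In each of the six iterations,
\[
\min_j\mu(Y\cap R'_j)\le\E[\mu(Y\cap R'_i)]=\sum_{u\in Y}\mu(u)p(u)\le\tfrac78\,\mu(Y).
\]
The final set $Y$ therefore has $\mu(Y)\le(7/8)^6\tau<\tau/2$.

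For each of the six chosen indices $j$, the set $K'$ is connected and avoids
$X_j$, so it lies in one component of $K-X_j$. If this component differs from
$R'_j$ for some chosen $j$, then $\mu(K')\le\tau/2$ by Lemma~\ref{lem:look}.
Otherwise, $K'\subseteq Y$.
\end{proof}

We can now compare the cost of a phase with its progress.

\begin{lemma}\label{lem:phase}
If the target is $v$ and the phase returns $K'$, then its total cost is at most
$176\,(\Phi_K(v)-\Phi_{K'}(v))$. Moreover, $K'\ne K$.
\end{lemma}

\begin{proof}
Let $\tau$, $R_i$, $\mu_i$ and $\mu$ be those of the last round. By
Lemma~\ref{lem:cut}, all executions of line~\ref{line:cut} together cost at most
$16(\tau+\tau/2+\cdots)\le32\tau$. Line~\ref{line:median} is executed at most six
times, and costs at most $12\tau$ in total. The phase thus costs at most
$44\tau$.

The target was a candidate at the start of the last round, so
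$\Pr[v\in R_i]\ge\frac34$ by Lemma~\ref{lem:invariant}. Whenever $v\in R_i$,
applying \eqref{eq:preview} to the set $K\setminus K'$ gives
$c(A_i(K,v)\setminus K')\ge\tau-\mu_i(K')$. By \eqref{eq:drop} and
Lemma~\ref{lem:half},
\[
\Phi_K(v)-\Phi_{K'}(v)\ \ge\ \tau\Pr[v\in R_i]-\E[\mu_i(K')]
\ \ge\ \frac{3\tau}{4}-\frac{\tau}{2}\ =\ \frac{\tau}{4}.
\]
This proves both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derand}]
Start with $K=V$, and replace $K$ by $\textsc{Phase}(K)$ until the target is
found. Break all ties by a fixed rule, so that this is a deterministic strategy.
The bounds of Lemma~\ref{lem:phase} telescope, and the total cost on the target
$v$ is at most $176\,\Phi_V(v)=176\,\E[\cost_{\pi_i}(v)]$.

There are at most $n$ phases, each with $O(1+\log(c(V)/\min_u c(u)))$ rounds. A
round takes polynomial time, since there are at most $n+1$ distinct sets
$S_\rho$. Running the strategy once for each possible target produces its
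decision tree.
\end{proof}

By the minimax theorem, the best worst-case expected cost of a randomized
strategy equals the optimal average cost under the hardest target distribution.
Theorem~\ref{thm:derand} thus gives an approximate min--max formula for
treedepth.

\begin{corollary}\label{cor:minmax}
Let $a(G,c)=\max_w\min_\pi\sum_v w(v)\cost_\pi(v)$, where $w$ ranges over the
probability distributions on $V$. Then $a(G,c)\le\td(G,c)\le176\,a(G,c)$.
\end{corollary}

\section{Approximation Results}\label{sec:approx}

Applying Theorem~\ref{thm:derand} to the uniform distribution on the strategies
of Lemma~\ref{lem:mw} proves the following reduction.

\begin{theorem}\label{thm:reduction}
In polynomial time, and with polynomially many calls to an
$(\alpha,\beta)$-separator routine, one can compute a strategy whose worst-case
cost is at most $\frac{1408\,\alpha}{1-\beta}\,\td(G,c)$.
\end{theorem}

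It remains to supply the routines. We start with graphs of small treewidth.

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
A tree decomposition of width $O(\tw)$ can be computed in time
$2^{O(\tw)}n$~\cite{Kor}, and it restricts to every $K\subseteq V$. Given $K$ and
$w$, we find a partition $(P,X,Q)$ of $K$ that minimizes $c(X)$, subject to
$w(P),w(Q)\le\frac23w(K)$ and to there being no edge between $P$ and $Q$. This
is a standard dynamic program. Its states are the assignments of a bag to the
three parts, together with the weights placed in $P$ and in $Q$ so far. Since
$w(K)\le2n$, there are $2^{O(\tw)}n^2$ states per bag.

The resulting set $X$ is $\frac23$-balanced. Conversely, every
$\frac12$-balanced set extends to a feasible partition. If some component has
weight at least $w(K)/3$, let $P$ be that component. Otherwise, add components to
$P$ until its weight reaches $w(K)/3$ or none is left. In both cases, the
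remaining components form $Q$. We therefore have a $(1,\frac23)$-separator
routine, and Theorem~\ref{thm:reduction} applies.
\end{proof}

For polynomial time on general graphs, we use the following result on balanced
vertex separators.

\begin{theorem}[Feige, Hajiaghayi and Lee~\cite{FHL}]\label{thm:fhl}
There are a constant $\beta<1$ and a randomized polynomial-time algorithm with
the following property. Suppose that deleting some $s$ vertices from an
$N$-vertex graph leaves components with at most $N/2$ vertices each. Then with
high probability, the algorithm finds $O(s\sqrt{\log(s+2)})$ vertices whose
deletion leaves components with at most $\beta N$ vertices each. For graphs
excluding a fixed minor, $O(s)$ such vertices can be found.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
First assume unit costs. Given $K$ and $w$, return $K$ if $w(K)=1$. Otherwise,
attach $w(u)-1$ new leaves to each $u\in K$, obtaining a graph $H$ with
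$N=w(K)$ vertices. Let $s$ be the size of a smallest $\frac12$-balanced set of
$K$. Deleting this set from $H$ leaves components with at most $N/2$ vertices.
Also, $s\le\tw+1$, since some bag of any tree decomposition is
$\frac12$-balanced.

Apply Theorem~\ref{thm:fhl} to $H$, and replace each new leaf in the output by
its neighbor. Call the result $X$. A component of $K-X$, together with its new
leaves, avoids the original output, so its weight is at most $\beta N$. This is
a separator routine with $\alpha=O(\sqrt{\log(\tw+2)})$. Repetition makes all
calls succeed with high probability. If $G$ excludes a fixed minor, then it
excludes a clique minor of some fixed size $h\ge3$. Attaching leaves does not
create such a minor, so $\alpha=O(1)$ in this case.
Theorem~\ref{thm:reduction} now gives the first two claims.

For arbitrary costs, round each cost up to a multiple of $\max_v c(v)/n$. This
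adds at most $\max_v c(v)\le\td(G,c)$ to the cost of any search. At the price of
a factor $2$, we may thus assume that the costs are integers in
$\{1,\dots,n\}$. Replace each vertex $u$ by a clique of $c(u)$ copies, and join
the cliques of adjacent vertices completely. The resulting graph $G'$ has at
most $n^2$ vertices.

Given an order of $G$, list the copies of each vertex consecutively. By
\eqref{eq:path}, a copy of $u$ is queried in the search for a copy of $v$ only
if $u$ is queried in the search for $v$. Hence $\td(G')\le\td(G,c)$. Conversely,
given an order of $G'$, order the vertices of $G$ by their last copies. Suppose
that $u$ is the first vertex of a $u$--$v$ path. Then each copy of $u$ is the
first vertex of a path to the last copy of $v$, namely the path through the last
copies of the other vertices. So the cost of $v$ is at most the number of
queries made for its last copy. Applying the unit-cost algorithm to $G'$ gives
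the ratio $O(\sqrt{\log n})$.
\end{proof}

\section{Conclusion and Open Problems}

We showed that when a query reveals the component containing the target,
randomization saves at most a constant factor, for all targets simultaneously.
Worst-case search therefore reduces to average-case search, and hence to finding
balanced separators. This yields the ratio $O(\sqrt{\log\tw})$ for treedepth in
polynomial time, and a constant ratio in single-exponential time, on graphs
excluding a minor, and on trees with costs.

Several questions remain.
\begin{enumerate}
\item What is the best constant in Theorem~\ref{thm:derand}? It lies between $2$
and $176$. We have not tried to optimize any of our constants.
\item Does search on trees with costs have a polynomial-time approximation
scheme? Our method loses a constant factor in each of its steps.
\item Is there a converse to Theorem~\ref{thm:reduction}? That is, does an
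$\alpha$-approximation for treedepth give an $O(\alpha)$-approximation for
balanced separators, or for treewidth?
\item Can a similar derandomization bring the ratio for pathwidth or cutwidth
down to $O(\sqrt{\log n})$?
\end{enumerate}

\appendix

\section{Other Query Models on Trees}\label{app:trees}

We complete the proof of Theorem~\ref{thm:trees}. Both remaining variants involve
vertices that are never queried. For an independent set $B$ of a tree $T$, let
$T^B$ be the graph obtained by deleting $B$ and turning the neighborhood of each
$b\in B$ into a clique. This graph is connected, but its treewidth may be large.

\begin{lemma}\label{lem:forbidden}
Given $T$, $B$ and $c$, the value $\td(T^B,c)$ can be approximated within a
constant factor in polynomial time.
\end{lemma}

\begin{proof}
Let $X\subseteq K\subseteq V(T^B)$. Two vertices of $K\setminus X$ are connected
in the subgraph of $T^B$ induced by $K\setminus X$ exactly when they are
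connected in the subforest of $T$ induced by $(K\setminus X)\cup B$. We can
therefore run the dynamic program from the proof of Theorem~\ref{thm:fpt} on the
forest induced by $K\cup B$, giving the vertices of $B$ weight $0$ and excluding
them from $X$. This is a polynomial-time $(1,\frac23)$-separator routine for
$T^B$, so Theorem~\ref{thm:reduction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
We first consider edge queries. A query deletes an edge of the candidate subtree
and reveals the side containing the target, and the search ends when one vertex
remains. Subdivide every edge, giving the new vertex the cost of the edge. Let
$T$ be the subdivided tree, and let $B$ be the set of original vertices. Then
$T^B$ is the line graph of the original tree, and in both games, strategies are
orders of the edges.

Fix such an order. If $e$ is the last edge queried for a target $x$, then the
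queries made for $x$ are exactly those made for the target $e$ in $T^B$.
Conversely, all queries made for a target $e$ in $T^B$ are also made for either
endpoint of $e$. The worst-case costs in the two games are thus equal, and
Lemma~\ref{lem:forbidden} applies.

Now consider vertex queries in a tree $T$, where the search ends as soon as only
one candidate remains. Let $D$ be the optimal worst-case cost, and let $h\le D$
be the largest cost of a vertex that some fixed optimal strategy ever queries.
The set $B=\{v:c(v)>h\}$ is independent, because two adjacent targets cannot be
distinguished without querying one of them. We try each vertex cost as the value
of $h$, skip those for which $B$ is not independent, and keep the best result.

Consider any order of $T$ that places $B$ last. By \eqref{eq:path}, the set
$A_\pi$ of a target $v\notin B$ is the same in $T$ as in $T^B$. The optimal
strategy is given by such an order, and also querying the last candidate adds at
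most $h$ for targets outside $B$. Hence $\td(T^B,c)\le D+h\le2D$.

Conversely, take the order of $T^B$ provided by Lemma~\ref{lem:forbidden}, and
append $B$. A target outside $B$ costs no more than it does in $T^B$. A target
$b\in B$ shares its candidate set with its last neighbor $v$ until $v$ is
queried, and is then the only candidate. So $b$ costs what $v$ costs in $T^B$.
The worst-case cost is therefore $O(D)$.
\end{proof}

\end{document}
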